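# Prediction-Correction Interior-Point Method for Gaussian Linear Programs in Polylogarithmically Many Steps

Claude

*Autonomous unpublished manuscript*

**Abstract**—In this paper, we prove that an interior-point method solves random linear programs in a number of steps that is polylogarithmic in their size. We consider $m$ independent Gaussian constraints in $n$ variables, with $m/n$ above 2 and bounded away from it, and we track the minimizer of a time-varying barrier function. Each step has two parts: (*i*) a *prediction* of the drift of the minimizer, and (*ii*) a safeguarded Newton *correction* that reuses the same Hessian. We show that, with high probability, the prediction is spread almost evenly over the constraints, which permits long steps. The exact optimal vertex is found in $O(\sqrt{m/n}\log^9m)$ steps with the logarithmic barrier, and in $O(\log^9 m)$ steps with a localized version of it. The previous rigorous bounds known to us for random linear programs grow polynomially with the dimension.

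## I. Introduction

Interior-point methods solve a linear program with $m$ constraints and $n$ variables in $O(\sqrt m)$ iterations per digit of accuracy [2]. Weighted barriers reduce this to $\sqrt n$ times a polylogarithmic factor [3], and some polynomial factor is unavoidable for the classical methods in the worst case [4], [5]. In computations, however, the iteration count grows roughly like the logarithm of the dimension. Explaining this discrepancy is a long-standing problem [6].

For the simplex method, the analogous discrepancy was explained by studying random programs [7], [8]. The same approach has been applied to interior-point methods [9]–[13]. These analyses control how many digits are needed, but they retain a polynomial number of iterations per digit. The average curvature of the central path has also been bounded [14], without yielding an iteration count. Mizuno, Todd, and Ye [15] derived a logarithmic "anticipated" count by supposing that every iteration meets a uniformly random subspace. That derivation is heuristic, because the subspace is rescaled by the iterate, and the iterate depends on the data. To our knowledge, it has remained open whether an interior-point method needs only polylogarithmically many iterations in a standard random model.

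In this paper, we answer this question affirmatively for the Gaussian case of Borgwardt's model [7]. We start from the idea of Fazlyab, Paternain, Preciado, and Ribeiro [1], who track the minimizer of a time-varying barrier function by adding a prediction term to Newton's method. They observed numerically that this also accelerates the solution of static problems, but did not bound the number of steps. We show that this number is governed by a weighted $\ell_\infty$ norm of the prediction term. We then bound that norm using the exact distribution of the data given the tracked point.

Several tools are borrowed. Our safeguard is a form of the quadratic extension used in [16], [17]. The conditioning is a Kac–Rice computation, as in the study of empirical risks [18]. Leave-one-out arguments for convex programs appear in [19], and rounding to a vertex is analyzed for random programs in [9], [12].

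Section II describes the model and the barriers. Section III defines the method (Sections III-A and III-B), bounds the prediction term (Section III-C), and derives the main result, Theorem 1 (Section III-D). Section IV gives an application to parallel computation, and Section V concludes. The auxiliary results are proved in the Appendix.

*Notation.* We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $L=\log m$. Products, quotients, and scalar functions of vectors are taken entrywise. The vector $v_I$ is $v$ with the entries outside $I$ set to zero. The matrix $A_I$ consists of the rows in $I$, and $A_{-j}$ omits row $j$.

We write $a\lesssim b$ for $a\le Cb$. A statement holds *with overwhelming probability* (w.o.p.) if, for every fixed $K$, it fails with probability at most $m^{-K}$ for large $m$. Implicit constants, and the meaning of "large", depend only on $K$ and the constant $\beta$ below. We take $m$ large throughout and use union bounds over polynomially many events without comment.

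## II. Problem Statement

Let $A\in\mathbb R^{m\times n}$ have rows $a_j^\top$, and consider the linear program
$$x^\star:=\operatorname{argmax}\ c^\top x\quad\text{s.t.}\quad Ax\le \mathbf 1. \tag{1}$$

**Assumption 1 (Gaussian data).** The entries of $A$ are independent standard Gaussians, and $c$ is a fixed unit vector.

**Assumption 2 (Enough constraints).** We have $m\ge(2+\beta)n$ for a fixed $\beta>0$.

Both assumptions are in force from now on. The second loses little: if $m\le(2-\beta)n$, then (1) is unbounded with probability tending to one [20]. Computations are in exact real arithmetic.

We use two barriers on $(-\infty,1)$, each with parameters $(q,\rho)$:
$$\begin{aligned}
\text{logarithmic:}\quad&\psi(u)=-\log(1-u)-u, &&(q,\rho)=(0,1),\\
\text{localized:}\quad&\psi(u)=\frac{\rho u^2}{2}+\sum_{k>q}\frac{u_+^k}{k}, &&(q,\rho)=(\lceil 8L\rceil,\ n/m).
\end{aligned}$$
The localized barrier keeps only the tail of the Taylor series of the logarithm, and its derivative is $\rho u+u_+^q/(1-u)$. Like the weights in [3], it reduces the influence of distant constraints. We put $m_*=\rho m$, which equals $m$ in the first case and $n$ in the second.

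The trajectory to be tracked is
$$\hat x(t):=\operatorname*{argmin}_x\Phi(x,t),\qquad \Phi(x,t)=\sum_{j}\psi(a_j^\top x)-\tau(t)\,c^\top x,\qquad \tau(t)=e^t/m. \tag{2}$$
With a strictly feasible point $x$ we associate the vectors
$$u=Ax,\quad s=\mathbf 1-u,\quad z=\psi'(u),\quad d=\psi''(u),\quad \sigma=d^{-1/2},\quad h=\sigma z,$$
and the matrix $D=\operatorname{diag}(d)$. We measure slacks in the coordinate $\zeta(s)=qs+\log s$.

**Lemma 1.** For either barrier and every scalar $u<1$:

(a) $\psi\ge0$, $uz>0$ if $u\ne0$, $uz\ge\rho u_+^2$, and $|h|\le2|u|$.

(b) $d\ge\rho/(1+|u|)^2$, and $d\lesssim\rho$ if $u\le1/2$.

(c) $\min(d,\sqrt d)\lesssim L\,uz$ if $u\ge1/2$.

(d) $|\psi'''(u)|\le2\zeta'(s)d$, and $\sqrt d\le\zeta'(s)\le\min(2q+2\sqrt d,\ m\sqrt d)$.

*Proof:* Appendix B. ∎

## III. Prediction-Correction Methods for Gaussian Linear Programs

### A. The Prediction Term

For (2), the dynamical system of [1] is
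$$\dot x=-\nabla_{xx}^{-1}\Phi\,\big[\alpha\nabla_x\Phi+\nabla_{xt}\Phi\big]. \tag{3}$$
On the trajectory $\hat x(t)$ we have $A^\top z=\tau c$, so the correction term vanishes. The prediction term gives $A^\top DA\dot x=\tau c=A^\top z$. Equivalently,
$$\dot u=\sigma\,(Ph), \tag{4}$$
where $P$ is the orthogonal projection onto $V=\operatorname{range}(D^{1/2}A)$. We define the *speed* of the trajectory by
$$S:=\Big\|\frac{d}{dt}\zeta(s)\Big\|_\infty=\max_j\ \zeta'(s_j)\,\sigma_j\,|(Ph)_j|. \tag{5}$$
For the logarithmic barrier, $S=\|Ph\|_\infty$. The classical factor $\sqrt m$ corresponds to bounding this quantity by the Euclidean norm $|h|$.

### B. Discrete-Time Implementation

Set $x_0=0$, $\delta=L^{-8}\sqrt{n/m_*}$, and $t_k=k\delta$. Let $u^k,s^k,d^k,D_k$ be associated with $x_k$. Let $[v]_j$ be the point nearest to $v$ in the interval
$$J_j=\Big\{v:\ |v-u^k_j|\le \frac1{20\,\zeta'(s^k_j)}\Big\},$$
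and continue $\psi'$ linearly outside this interval:
$$\bar z_j(v)=\psi'([v]_j)+d^k_j\,(v-[v]_j).$$
One *step* computes $x_{k+1}$ from $x_k$ by applying the following map $\lceil L\rceil$ times:
$$T_k(x)=x-(A^\top D_kA)^{-1}\big[A^\top\bar z(Ax)-\tau(t_{k+1})c\big]. \tag{6}$$
The first application is an Euler step of (3) with $\alpha\delta=1$ and a difference quotient in place of $\nabla_{xt}\Phi$. The remaining applications are corrections with the same Hessian.

After each step, let $B$ index the $n$ smallest slacks, and solve $A_Bx=\mathbf 1$ and $A_B^\top\lambda=c$. If $Ax\le\mathbf 1$ and $\lambda\ge0$, the method stops and returns $x$, which is then certified to be optimal. It reports failure if some $x_k$ is not strictly feasible.

The next proposition shows that a step succeeds whenever no single slack changes much, even if the step is long in the Hessian norm. Write $\hat s(t)$ for the slacks of $\hat x(t)$.

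**Proposition 1.** Suppose that
$$\|\zeta(s^k)-\zeta(\hat s(t_k))\|_\infty\le\tfrac1{100},\qquad \|\zeta(\hat s(t_{k+1}))-\zeta(\hat s(t_k))\|_\infty\le\tfrac1{50}.$$
Then $x_{k+1}$ is strictly feasible, and the first inequality holds with $k+1$ in place of $k$.

*Proof:* Appendix C. ∎

### C. Size of the Prediction Term

We begin with bounds that hold on the whole polytope.

**Lemma 2.** The following hold w.o.p.

(a) $\|A\|\lesssim\sqrt m$, $\max_j|a_j|\lesssim\sqrt{nL}$, and $|(A_{-j}x)_+|\gtrsim\sqrt m\,|x|$ for all $j$ and $x$.

(b) Every strictly feasible $x$ satisfies $|x|\lesssim1$ and $|h|\lesssim\sqrt{m_*L}$.

(c) For every objective vector, the trajectory exists and $S\lesssim L^2\sqrt{m_*}$ at all times.

*Proof:* Appendix D. ∎

We need to improve (c) by a factor $\sqrt n$, up to logarithms. In Lemmas 3 and 4 and Proposition 2, we assume $n\ge3L^5$, fix a number $\tau>0$, and replace $c$ by a standard Gaussian vector independent of $A$. The vector $u$ and the subspace $V$ then refer to the solution of $A^\top z=\tau c$. Put
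$$\eta=\min(1,\ \tau\sqrt n/m_*).$$

**Lemma 3.** W.o.p., with constants independent of $\tau$,
$$\|u\|_\infty\lesssim\eta\sqrt L,\quad |u|\gtrsim\eta\sqrt{m/L},\quad \sum_j\min(d_j,\sqrt{d_j})\lesssim \frac{L\tau\sqrt n}{\eta},\quad |h|\lesssim\sqrt{m_*L}. \tag{7}$$

*Proof:* Appendix E. ∎

The conditions (7) involve $u$ alone, and we call $u$ *regular* if it satisfies them.

The main difficulty is that $D$ depends on $A$. We therefore compare $V$ with a subspace in which the weights are fixed. Given a deterministic nonzero $u<\mathbf 1$, let $G\in\mathbb R^{m\times n}$ and $g_0\in\mathbb R^n$ be independent and standard Gaussian. Put
$$W=D^{1/2}G,\qquad H=W^\top W,\qquad V_0=\operatorname{range}(W).$$
Let $P_0$ be the orthogonal projection onto $V_0$, and let $Q_0=I-P_0$. Define
$$f=u/\sigma,\qquad w=P_0h+\tau WH^{-1}g_0,\qquad V_u=(V_0\cap w^\perp)+\operatorname{span}(f). \tag{8}$$
Thus $V_u$ is obtained from $V_0$ by exchanging one direction. The next lemma says that this exchange captures the dependence between $D$ and $A$ as far as rare events are concerned.

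**Lemma 4.** For every Borel set $\mathcal E$ of pairs consisting of a vector and a subspace,
$$\Pr[(u,V)\in\mathcal E]\le n\,\sup_{u'}\ \Pr[(u',V_{u'})\in\mathcal E]^{1/2}.$$

*Proof:* Appendix F. ∎

The law of $V_0$ is invariant under changes of sign of the coordinates, so $P_0h$ has small entries. The following proposition shows that the exchange preserves this property.

**Proposition 2.** Let $u$ be regular, and let $P$ be the orthogonal projection onto $V_u$. Then w.o.p., with constants independent of $u$ and $\tau$,
$$\max_j\,(1+\sigma_j)|(Ph)_j|\lesssim L^{13/2}\sqrt{m_*/n}.$$

*Proof:* Appendix H. ∎

We now return to a fixed unit vector $c$ and to arbitrary $n\geq 1$.

**Proposition 3.** W.o.p., for all $0\le t\le t'\le m$,
$$\|\zeta(\hat s(t'))-\zeta(\hat s(t))\|_\infty\lesssim L^{15/2}\sqrt{m_*/n}\,(t'-t)+1/m.$$

*Proof:* Appendix I. ∎

### D. Exact Termination

It remains to decide how long the trajectory must be followed.

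**Lemma 5.** Fix $K>0$. With probability at least $1-m^{-K}$, the solution $x^\star$ is a nondegenerate vertex with basis $B^\star$, and for all $t\ge(2K+14)L$,
$$\max_{j\in B^\star}\hat s_j(t)\le\tfrac12\min_{j\notin B^\star}\hat s_j(t).$$

*Proof:* Appendix J. ∎

**Theorem 1.** For all $\beta,K>0$ there are $C$ and $m_0$ with the following property. Under Assumptions 1 and 2 with $m\ge m_0$, the method of Section III-B returns the optimal vertex of (1), with probability at least $1-m^{-K}$, within

- $C\sqrt{m/n}\,\log^9m$ steps for the logarithmic barrier;
- $C\log^9m$ steps for the localized barrier.

Each step uses one Hessian, $\lceil\log m\rceil$ linear solves with it, and one optimality test.

*Proof:* At $t=0$, Lemmas 1(a) and 2(a) give $m_*|\hat x|^2\lesssim u^\top z=c^\top\hat x/m$. Hence $|A\hat x(0)|\lesssim m^{-1/2}$, and $x_0=0$ satisfies the first hypothesis of Proposition 1.

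By Proposition 3, one step changes $\zeta(\hat s)$ by $O(L^{-1/2})\le1/50$ as long as $t_{k+1}\le m$. By induction, the slacks of $x_k$ are within a factor $e^{1/100}$ of those of $\hat x(t_k)$. Lemma 5, applied with $K+1$, shows that the test selects $B^\star$ once $t_k\ge(2K+16)L$. This takes $O(L/\delta)=O(L^9\sqrt{m_*/n})$ steps. ∎

**Remark 1 (Proportional Dimensions).** If $m=O(n)$, the logarithmic barrier itself gives a polylogarithmic bound. The worst-case bounds [2], [3] are of order at least $\sqrt n$ in this regime.

**Remark 2 (The Linear Term).** Run the system of [1] on (1) from the origin, with zero slack variable and barrier parameter $c_0e^{\alpha t}$. Its gradient decays as $e^{-\alpha t}$, which gives $A^\top(1/s-\mathbf 1)=c_0(e^{\alpha t}-1)c$. Up to a change of time, this is our logarithmic trajectory. The term $-u$ in $\psi$ therefore removes the need for a centering phase.

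**Remark 3 (Scope).** The theorem is asymptotic, and we have not optimized the exponents or $m_0$. The proof uses Gaussianity in an essential way. It does not cover other rotation-invariant distributions, smoothed analysis, or the step rules of commercial solvers.

## IV. Application to Parallel Computation

Linear programming is P-complete [22], so polylogarithmic parallel time is not expected in the worst case. Gaussian instances behave differently.

With polynomially many processors, the matrices in one step can be inverted in $O(\log^2m)$ arithmetic depth [21]. The applications of (6) and the selection of the smallest slacks fit within the same depth. By Theorem 1 with the localized barrier, program (1) can be solved exactly by arithmetic operations and comparisons in depth $O(\log^{11}m)$, with probability at least $1-m^{-K}$.

## V. Conclusions

We have shown that a prediction-correction interior-point method finds the optimal vertex of a Gaussian linear program in polylogarithmically many steps, for every $m\ge(2+\beta)n$. The safeguarded correction makes the step length depend only on the largest relative change of a slack. Given the slacks, the relevant subspace is comparable to a sign-invariant one with a single direction exchanged, and this keeps the largest change small. The argument gives a rigorous replacement for the independence heuristic of [15] in this model.

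## Appendix

### A. Standard Tools

Below, $\Gamma$ is a standard Gaussian matrix with $k$ rows, and $M\succeq0$ is a fixed matrix.

**(T1)** (Hanson–Wright [23].) If $\xi$ is standard Gaussian or a vector of independent uniform signs, then w.o.p.
$$\tfrac12\operatorname{tr}M-CL\|M\|\le\xi^\top M\xi\le2\operatorname{tr}M+CL\|M\|.$$
In particular, $|v^\top\xi|\lesssim\sqrt L\,|v|$ for fixed $v$.

**(T2)** (Chevet–Gordon, with Gaussian concentration [24].) W.o.p.,
$$\|\Gamma M^{1/2}\|\le\sqrt{\operatorname{tr}M}+(\sqrt k+C\sqrt L)\|M\|^{1/2}.$$

**(T3)** (Gordon [25], [26].) Let $X$ be a compact set of unit vectors and $Y$ a compact subset of the unit ball. For independent standard Gaussian vectors $\xi,\xi'$,
$$\Pr\Big[\min_{x\in X}\max_{y\in Y}y^\top\Gamma x<a\Big]\le2\Pr\Big[\max_{y\in Y}\xi^\top y-\max_{x\in X}|\xi'^\top x|\le a\Big].$$

**(T4)** (Relative Vapnik–Chervonenkis bounds [27].) For a halfspace of $\mathbb R^n$, let $\pi$ be its Gaussian measure and $\#$ the number of rows of $A$ in it. W.o.p., all halfspaces satisfy $\#\le2m\pi+CnL$ and $m\pi\le2\#+CnL$.

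**(T5)** (Anderson [28].) If $\xi$ is a centered Gaussian vector and $v$ is fixed, then $\Pr[|v+\xi|\le a]\le\Pr[|\xi|\le a]$.

### B. Proof of Lemma 1

For the logarithmic barrier, $z=u/s$, $d=s^{-2}$, $h=u$, and $\zeta'=1/s$. All the claims follow directly.

For the localized barrier,
$$z=\rho u+\frac{u_+^q}{s},\qquad d=\rho+\frac{qu_+^{q-1}}s+\frac{u_+^q}{s^2},\qquad h^2\le2\rho u^2+2u_+^q. \tag{9}$$
These formulas give (a), $d\ge\rho$, and $\sqrt d\le q+1/s$.

If $u\le1/2$, then $d-\rho$ and $|\psi'''|$ are $O(q^22^{-q})$, which is less than $\rho$. This completes (b) and bounds $\psi'''$ in this range. If $u\ge1/2$, each term of $d$ has logarithmic derivative between $0$ and $2q+2/s$, which bounds $\psi'''$ in the remaining range.

If $s\ge1/q$, then $\zeta'\le2q$, and $d\le3qz$ provided $u\ge1/2$. If $s<1/q$, then $u^q\ge1/4$, so $1/(2s)\le\sqrt d\le2/s\le8z$. These two cases give (c) and $\zeta'\le2q+2\sqrt d$. Finally, $d\ge1/m$ implies $2q+2\sqrt d\le m\sqrt d$. ∎

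### C. Proof of Proposition 1

On $J_j$ the slack is at least $\frac{19}{20}s_j^k$, so $\zeta'\le\frac{20}{19}\zeta'(s^k_j)$. By Lemma 1(d), $|\log(\psi''/d_j^k)|\le2/19$ on $J_j$. Thus all difference quotients of $\bar z_j$ lie in $[\frac78d^k_j,\frac98d^k_j]$.

It follows that
$$T_k(x)-T_k(x')=(A^\top D_kA)^{-1}A^\top\Delta A(x-x')$$
for a diagonal matrix $\Delta$ with $-D_k/8\preceq\Delta\preceq D_k/8$. So $T_k$ is a $1/8$-contraction of $\mathbb R^n$ in the norm $|D_k^{1/2}Ax|$.

Put $\hat u=A\hat x(t_{k+1})$. By hypothesis, $\zeta$ changes by at most $0.03$ between $s^k_j$ and $1-\hat u_j$, and hence so does $\log s$. Therefore
$$\zeta'(s_j^k)|\hat u_j-u_j^k|\le0.03e^{0.03}<0.04.$$
In particular $\hat u_j\in J_j$, so $\hat x(t_{k+1})$ is the fixed point of $T_k$. Since $\sqrt d\le\zeta'$, its distance from $x_k$ is at most $\sqrt m$.

After $\lceil L\rceil$ applications, the distance is at most $m^{-3/2}$. Since $\zeta'\le m\sqrt d$, we obtain $\zeta'(s_j^k)|u_j^{k+1}-\hat u_j|\le m^{-1/2}$. Hence $u_j^{k+1}\in J_j$, which gives strict feasibility, and the error in $\zeta$ is at most $\frac{20}{19}m^{-1/2}\le1/100$. ∎

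### D. Proof of Lemma 2

(a) The first two bounds follow from (T2) and (T1). For the third, apply (T3) to $A_{-j}$, with $X$ the unit sphere and $Y$ the nonnegative part of the unit ball. By Gaussian concentration and Assumption 2, w.o.p.
$$|\xi_+|-|\xi'|\ge\sqrt{m/2}-\sqrt n-C\sqrt L\gtrsim\sqrt m.$$

(b) Feasibility gives $|(Ax)_+|\le\sqrt m$, so $|x|\lesssim1$ and $|u|\lesssim\sqrt m$. This settles the logarithmic case. In the localized case, by (9), it suffices to show that $\sum_j(u_j)_+^q\lesssim nL$.

Let $F$ be the standard Gaussian tail function, and put $a=\min(1/|x|,\sqrt{2L})$. No row satisfies $a_j^\top x>1$, so (T4) gives $F(1/|x|)\lesssim nL/m$. Since $F(\sqrt{2L})\le1/m$, we have $F(a)\lesssim nL/m$.

The hazard rate $-F'/F$ is at most $a+1$ on $[0,a]$. Hence $F(v/|x|)\le F(va)\le F(a)e^{3L(1-v)}$ for $v\in[0,1]$. A second use of (T4) gives
$$\sum_j(u_j)_+^q=\int_0^1qv^{q-1}\#\{j:u_j>v\}\,dv\lesssim nL+nL\int_0^1qe^{-(q-1-3L)(1-v)}dv\lesssim nL.$$

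(c) The polytope is bounded, so the trajectory exists. For the logarithmic barrier, $S\le|h|$. For the localized barrier, (4) and (a) give
$$\sqrt n\,|\dot x|\lesssim|D^{1/2}A\dot x|\le|h|\lesssim\sqrt{nL}.$$
Lemma 1(d) then yields $S\le2|h|+2q\max_j|a_j||\dot x|\lesssim L^2\sqrt n$. ∎

### E. Proof of Lemma 3

We work on the event of Lemma 2, which contains the last bound in (7). Since $n\ge3L^5$, the norm $|c|$ is of order $\sqrt n$ w.o.p. We have $m_*|x|^2\lesssim u^\top z=\tau c^\top x$ and $|x|\lesssim1$, so $|x|\lesssim\eta$.

Let $x^{(j)}$ be the minimizer with row $j$ omitted, and set it to zero if there is none. The same argument gives $|x^{(j)}|\lesssim\eta$. The gradient of the reduced objective is $-z_ja_j$ at $x$ and zero at $x^{(j)}$. By convexity, $z_j(u_j-a_j^\top x^{(j)})\le0$. Since $z_j$ has the sign of $u_j$, we get $|u_j|\le|a_j^\top x^{(j)}|$. The point $x^{(j)}$ is independent of $a_j$, so (T1) gives the first bound.

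For the second bound, let $x'=ac/|c|$ with $a=\kappa\eta/\sqrt L$. If the constant $\kappa$ is small, then $\|Ax'\|_\infty\le1/2$ w.o.p. Lemma 1(b) gives $\sum_j\psi(a_j^\top x')\lesssim m_*a^2$. Comparing the objective at $x$ and $x'$, and using $\psi\ge0$, we find
$$\frac{c^\top x}{|c|}\ge a-\frac{Cm_*a^2}{\tau\sqrt n}\ge a-\frac{Ca^2}\eta\ge\frac a2.$$
Thus $|u|\gtrsim\sqrt m\,|x|\gtrsim\eta\sqrt{m/L}$.

Finally, Lemma 1(b) and (c) give
$$\sum_j\min(d_j,\sqrt{d_j})\lesssim m_*+L\,u^\top z\lesssim m_*+L\tau\sqrt n\lesssim L\tau\sqrt n/\eta.$$
This is the third bound. ∎

### F. Proof of Lemma 4

For $A$ of full column rank, the map $x\mapsto A^\top z/\tau$ is injective on $\{Ax<\mathbf 1\}$, and its Jacobian is $A^\top DA/\tau$. Change variables from $c$ to $x$. On the event that the minimizer exists, the pair $(x,A)$ has density proportional to
$$\mathbf 1\{Ax<\mathbf 1\}\ \exp\big(-|A^\top z|^2/2\tau^2\big)\ \det(A^\top DA)$$
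with respect to Lebesgue measure in $x$ and Gaussian measure in $A$.

Fix $x\ne0$, and use an orthonormal basis beginning with $x/|x|$. Then $A=[u/|x|,\ G']$. Under the Gaussian measure, $G'$ is an $m\times(n-1)$ standard Gaussian matrix independent of $u$. Both $z$ and $D$ are functions of $u$.

Let $\nu$ be the law under which the columns of $G'$ are independent centered Gaussians with covariance $(I+zz^\top/\tau^2)^{-1}$. The conditional law of $G'$ given $(x,u)$ has density $\chi/\mathbb E_\nu\chi$ with respect to $\nu$, where
$$\chi=\det(Z^\top Z),\qquad Z=\big(I-ff^\top/|f|^2\big)D^{1/2}G'.$$

Under $\nu$, the columns of $Z$ are independent, identically distributed centered Gaussians. Diagonalize their covariance and apply the Cauchy–Binet formula. This writes $\chi$ as a nonnegative linear combination of variables $\det(\Gamma)^2$, where each $\Gamma$ is a square standard Gaussian matrix of order $n-1$.

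Each such variable is distributed as a product of independent chi-square variables with $1,\dots,n-1$ degrees of freedom. Therefore
$$\frac{\mathbb E\det(\Gamma)^4}{(\mathbb E\det(\Gamma)^2)^2}=\prod_{i=1}^{n-1}\frac{i+2}i\le n^2.$$
Minkowski's inequality gives $(\mathbb E_\nu\chi^2)^{1/2}\le n\,\mathbb E_\nu\chi$. By Cauchy–Schwarz, the conditional probability of any event is at most $n$ times the square root of its $\nu$-probability.

It remains to show that, under $\nu$, the subspace $V=\operatorname{span}(f)+\operatorname{range}(D^{1/2}G')$ has the law of $V_u$. Append the row $g_0^\top$ to $G$ to form $\tilde G$, and put $\tilde z=(z,\tau)$. The vector $b=\tilde G^\top\tilde z=W^\top h+\tau g_0$ is independent of the projections of the columns of $\tilde G$ onto $\tilde z^\perp$.

Let the columns of $O$ be an orthonormal basis of $b^\perp$, chosen as a measurable function of $b$. The columns of $\tilde GO$ are then independent standard Gaussians in $\tilde z^\perp$. Their first $m$ coordinates have covariance
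$$I-\frac{zz^\top}{|z|^2+\tau^2}=(I+zz^\top/\tau^2)^{-1}.$$
So $GO$ has law $\nu$. Since $W^\top w=b$, we have $\operatorname{range}(WO)=V_0\cap w^\perp$, as required. ∎

### G. Weighted Gaussian Matrices

For fixed positive numbers $\sigma_j$, write
$$\ell_j(\gamma)=\frac{\gamma}{\sigma_j^2+\gamma},\qquad N(\gamma)=\sum_j\ell_j(\gamma).$$
The next lemma requires no bound on the ratios of the $\sigma_j$.

**Lemma 6.** Let $\Gamma$ have at most $m$ independent standard Gaussian rows $g_j\in\mathbb R^k$. Put $H=\sum_jg_jg_j^\top/\sigma_j^2$, and let $r\ge2L^2$.

(a) If $N(\gamma)\ge k+r/2$, then w.o.p. $\operatorname{tr}H^{-1}\lesssim\gamma$ and $\|H^{-1}\|\lesssim\gamma/r$.

(b) Suppose $N(\gamma)\ge k+r$. Let $I$ be a fixed set of at most $r/2$ rows, and let $H_{-I}$ omit them. Then w.o.p. $\|\Gamma_IH^{-1}\Gamma_I^\top\|\le\|\Gamma_IH_{-I}^{-1}\Gamma_I^\top\|\lesssim\gamma$.

(c) If $N(\gamma)\le k-r$, then w.o.p. $\operatorname{tr}(H+(r/\gamma)I)^{-1}\ge\gamma/4$.

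*Proof:* Let $H'$ be the sum over a fixed subset of the rows, and put $R=(H'+\theta I)^{-1}$ with $\theta>0$. Define $R_j$ likewise with row $j$ omitted, and put $\omega_j=g_j^\top R_jg_j$. The Sherman–Morrison formula gives
$$k-\theta\operatorname{tr}R=\sum_j\frac{\omega_j}{\sigma_j^2+\omega_j}, \tag{10}$$
where the sum runs over the subset. Since $\operatorname{tr}R\le\operatorname{tr}R_j\le\operatorname{tr}R+1/\theta$, (T1) gives w.o.p.
$$\tfrac12\operatorname{tr}R-CL/\theta\le\omega_j\le2\operatorname{tr}R+CL/\theta. \tag{11}$$

For (c), take all rows and $\theta=r/\gamma$. If $\operatorname{tr}R<\gamma/4$, then (11) gives $\omega_j\le\gamma$. The right side of (10) is then at most $k-r$, while the left side exceeds $k-r/4$. This is a contradiction.

For (a), put $r'=r/2$, and reserve a set $J$ of rows with $r'/2-1\le\sum_{j\in J}\ell_j(\gamma)\le r'/2$. Form $H'$ from the other rows, and take $\theta=r'/(1000\gamma)$. If $\operatorname{tr}R\ge4\gamma$, then $\omega_j\ge\gamma$, and the right side of (10) exceeds $k$. Hence $\operatorname{tr}R<4\gamma$.

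We claim that $H\succeq\theta I$. Condition on $H'$. It suffices to consider the set $X$ of unit vectors with $x^\top H'x\le\theta$, and these satisfy $x^\top R^{-1}x\le2\theta$. Put $\Lambda=\operatorname{diag}(\sqrt{\ell_j(\gamma)})_{j\in J}$. By (T1), w.o.p.
$$|\Lambda\xi|^2\ge r'/5,\qquad \max_{x\in X}|\xi'^\top x|^2\le2\theta\,\xi'^\top R\xi'\le r'/50.$$
Apply (T3), with $Y$ the image of the unit ball under $\Lambda$. It gives $|\Lambda\Gamma_Jx|\ge0.3\sqrt{r'}$ on $X$. Since $\sigma_j^{-2}\ge\ell_j(\gamma)/\gamma$, we get $x^\top Hx\ge0.09r'/\gamma\ge\theta$, which proves the claim. Consequently $2H\succeq H'+\theta I$, and $\operatorname{tr}H^{-1}\le8\gamma$.

For (b), apply (a) to $H_{-I}$, and then apply (T2) to the independent matrix $\Gamma_I$. ∎

### H. Proof of Proposition 2

Here $u$ is deterministic, $g_j^\top$ are the rows of $G$, and all random estimates hold w.o.p. Put $\|v\|_*=\max_j(1+\sigma_j)|v_j|$. By (7) and Lemma 1(a) and (b),
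$$\|h\|_\infty\lesssim\eta\sqrt L,\qquad \sigma_j^2\lesssim L/\rho.$$

*Step 1: Reduction to two directions.* Let $v_f=Q_0f/|Q_0f|$ and $v_w=w/|w|$. These vectors are almost surely well defined and orthonormal. By (8), $P=P_0-v_wv_w^\top+vv^\top$ for a unit vector $v$ in their span. Since $\|vv^\top-v_wv_w^\top\|\le1$,
$$\|Ph\|_*\le\|P_0h\|_*+\big(\|v_f\|_*+\|v_w\|_*\big)\big(|v_f^\top h|+|v_w^\top h|\big). \tag{12}$$
We will find a scale $r$ for which the two factors behave like $r^{-1/2}$ and $r^{1/2}$.

*Step 2: Choice of scale.* For $L^5\le r\le n/3$, define $\gamma_\pm$ by $N(\gamma_\pm)=n\pm r$. Since $N(2\gamma)\le2N(\gamma)$, we have $\gamma_+\ge2\gamma_-$ at $r=n/3$. Fix the smallest $r$ in the interval with $\gamma_+\ge2\gamma_-$. By continuity,
$$r=L^5\qquad\text{or}\qquad\gamma_+=2\gamma_-. \tag{13}$$
Also, $N(\gamma_+)\le4n/3$ gives $\gamma_+\le4(n/m)\max_j\sigma_j^2\lesssim L$.

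Partition the rows into $I_-=\{j:\sigma_j^2\le\gamma_-\}$, $I_+=\{j:\sigma_j^2\ge\gamma_+\}$, and the remainder $I_0$. For any $\gamma\in[\gamma_-,\gamma_+/2]$,
$$\ell_j(\gamma_+)-\ell_j(\gamma_-)\ge\ell_j(2\gamma)-\ell_j(\gamma)=\frac{y}{(y+1)(y+2)},\qquad y=\sigma_j^2/\gamma.$$
The left sides sum to $2r$. Choose $\gamma=\gamma_-$ on $I_-$, $\gamma=\gamma_+/2$ on $I_+$, and $\gamma$ with $y\in[1,2]$ on $I_0$. This gives the first inequality below, and choosing $\gamma=\gamma_-$ throughout gives the second:
$$\sum_{I_-}\frac{\sigma_j^2}{\gamma_-}+\#I_0+\sum_{I_+}\frac{\gamma_+}{\sigma_j^2}\le12r,\qquad \sum_j\ell_j(\gamma_-)\big(1-\ell_j(\gamma_-)\big)\le4r. \tag{14}$$

*Step 3: The projections $P_0$ and $Q_0$.* Lemma 6(a) and (b) at $\gamma_+$ give
$$\|H^{-1}\|\lesssim\gamma_+/r,\qquad (1+\sigma_j)\sqrt{(P_0)_{jj}}\lesssim1+\sqrt{\gamma_+}\lesssim\sqrt L. \tag{15}$$

Next, $V_0^\perp=D^{-1/2}\ker G^\top$, and $\ker G^\top$ is distributed as the range of an $m\times(m-n)$ standard Gaussian matrix $\Gamma$. Thus $D^{1/2}Q_0D^{1/2}$ has the law of $\Gamma(\Gamma^\top D^{-1}\Gamma)^{-1}\Gamma^\top$.

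Apply Lemma 6(b) with $1/\sigma_j$ in place of $\sigma_j$ and $\gamma=1/\gamma_-$. Its hypothesis holds because $\sum_j\sigma_j^2/(\sigma_j^2+\gamma_-)=m-n+r$. Hence each fixed principal block of $D^{1/2}Q_0D^{1/2}$ of order at most $r/2$ has norm $O(1/\gamma_-)$.

The set $I_-$ has at most $2N(\gamma_-)\le 2n$ elements, so it splits into $O(n/r)$ such blocks. Outside $I_-$ we have $d_j\le1/\gamma_-$. Therefore
$$(Q_0)_{jj}\lesssim\frac{\sigma_j^2}{\gamma_-},\qquad \|D^{1/2}Q_0\|^2\lesssim\frac n{r\gamma_-}. \tag{16}$$

Finally, let $E$ be a diagonal matrix of independent uniform signs. Replacing $G$ by $EG$ preserves its law, and replaces each $\Pi\in\{P_0,Q_0\}$ by $E\Pi E$. Applying (T1) to the signs gives, for each deterministic $v$,
$$(\Pi v)_j^2\lesssim L\sum_i\Pi_{ij}^2v_i^2,\qquad |\Pi v|^2\lesssim L\sum_i\Pi_{ii}v_i^2. \tag{17}$$
In particular,
$$|(P_0h)_j|\lesssim\eta L\sqrt{(P_0)_{jj}},\qquad |P_0h|\lesssim\eta L\sqrt n,\qquad \|P_0h\|_*\lesssim L^{3/2}. \tag{18}$$

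*Step 4: A lower bound on $|Q_0f|$.* Put $U=\sum_ju_j^2/(\sigma_j^2+\gamma_+)$. By (7),
$$U\gtrsim\rho|u|^2/L\gtrsim\eta^2m_*/L^2.$$
Splitting the rows according to whether $u_j>1/2$, and using Lemma 1(b), we get
$$\frac n{\gamma_+}\le\sum_j\frac1{\sigma_j^2+\gamma_+}\lesssim U+m_*\lesssim\frac{L^2U}{\eta^2}. \tag{19}$$

Put $\theta=\gamma_+r/(4n)$ and $\tilde\sigma_j^2=\sigma_j^2+\theta$. Define a symmetric matrix $M$ by
$$v^\top Mv=\min_b\sum_j(v_j-g_j^\top b)^2/\tilde\sigma_j^2.$$
Then $0\preceq M\preceq I/\theta$ and $|Q_0f|^2\ge u^\top Mu$.

For the weights $\tilde\sigma$, the value of $N$ at $\gamma_+$ is at least $(n+r)/(1+r/(4n))\ge n+r/2$. With $\tilde H_{-j}=\sum_{i\ne j}g_ig_i^\top/\tilde\sigma_i^2$, Lemma 6(b) gives
$$M_{jj}=\big(\tilde\sigma_j^2+g_j^\top\tilde H_{-j}^{-1}g_j\big)^{-1}\gtrsim(\sigma_j^2+\gamma_+)^{-1}.$$
Replacing $G$ by $EG$ replaces $M$ by $EME$. By (T1),
$$u^\top Mu\ge\tfrac12\sum_jM_{jj}u_j^2-CL\|u\|_\infty^2/\theta.$$
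The sum is $\gtrsim\eta^2n/(\gamma_+L^2)$ by (19). The subtracted term is $\lesssim\eta^2n/(\gamma_+L^3)$, because $r\ge L^5$. Hence
$$|Q_0f|\gtrsim\frac\eta L\sqrt{\frac n{\gamma_+}}\gtrsim\frac{\eta\sqrt n}{L^{3/2}}. \tag{20}$$

*Step 5: The direction $v_f$.* By (17) and (16),
$$\|Q_0f\|_\infty\lesssim\sqrt L\,\|u\|_\infty\|D^{1/2}Q_0\|\lesssim\eta L\sqrt{n/(r\gamma_-)}.$$
If $\gamma_+=2\gamma_-$, then (20) gives $\|v_f\|_\infty\lesssim L^2/\sqrt r$. Otherwise $r=L^5$ by (13), and $\|v_f\|_\infty\le1=L^{5/2}/\sqrt r$.

To include the weights, note that $\sigma_j(Q_0f)_j=u_j-g_j^\top b$, where $b$ minimizes $\sum_id_i(u_i-g_i^\top b)^2$. Let $b'$ minimize this sum with term $j$ omitted. Comparing the two minimizations gives
$$|u_j-g_j^\top b|\le|u_j-g_j^\top b'|,\qquad \sum_{i\ne j}d_i(u_i-g_i^\top b')^2\le|Q_0f|^2.$$
Since $d_i\gtrsim\rho/L$, Lemma 2(a) applied to $G$ yields $|b'|\lesssim\eta\sqrt L+\sqrt{L/m_*}\,|Q_0f|$. The vector $b'$ is independent of $g_j$. Thus (T1) and (20) give $\sigma_j|(v_f)_j|\lesssim L^{5/2}/\sqrt n$, and altogether
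$$\|v_f\|_*\lesssim L^{5/2}/\sqrt r. \tag{21}$$

We bound $v_f^\top h$ separately on the three sets of rows. By (14), (16), and (17),
$$|v_f^\top h_{I_-}|\le|Q_0h_{I_-}|\lesssim L\sqrt r,\qquad |v_f^\top h_{I_0}|\le|h_{I_0}|\lesssim\sqrt{Lr}.$$
For $I_+$, put $f'=f-f_{I_+}$, and randomize only the signs of the rows in $I_+$. This replaces $Q_0f'$ by $EQ_0f'$, so (T1) gives
$$|h_{I_+}^\top Q_0f'|\lesssim L|Q_0f'|\le L\big(|Q_0f|+|f_{I_+}|\big).$$
Also, $|h_{I_+}^\top Q_0f_{I_+}|\le|h||f_{I_+}|$. By (14), $|f_{I_+}|\lesssim\eta\sqrt{Lr/\gamma_+}$, so (20) gives $|f_{I_+}|/|Q_0f|\lesssim L^{3/2}\sqrt{r/n}$. Using $|h|\lesssim\sqrt{m_*L}$, we conclude that
$$|v_f^\top h|\lesssim L^2\sqrt{rm_*/n}. \tag{22}$$

*Step 6: The direction $v_w$.* Write $w=P_0h+p$ with $p=\tau WH^{-1}g_0$. Lemma 6(c) and (T1) give
$$|p|^2\ge\tau^2g_0^\top\big(H+(r/\gamma_-)I\big)^{-1}g_0\gtrsim\tau^2\gamma_-.$$
By (T5), applied conditionally on $G$, the same lower bound holds for $|w|^2$.

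We next bound $\gamma_-$ from below. With $\ell_j=\ell_j(\gamma_-)$, we have $\ell_j^3=\ell_j(1-\ell_j)y_j^2$, where
$$y_j=\frac{\gamma_-}{\sigma_j\sqrt{\sigma_j^2+\gamma_-}}\lesssim\sqrt{L\gamma_-}\,\min(d_j,\sqrt{d_j}).$$
Hölder's inequality, (14), and (7) give
$$(n-r)^3\le4r\Big(\sum_jy_j\Big)^2\lesssim r\gamma_-L^3\tau^2n/\eta^2.$$
Therefore
$$|w|\gtrsim\tau\sqrt{\gamma_-}\gtrsim\frac{\eta n}{L^{3/2}\sqrt r}. \tag{23}$$

Given $G$, the entry $p_j$ is a centered Gaussian with variance at most $\tau^2\|H^{-1}\|(P_0)_{jj}$. If $\gamma_+=2\gamma_-$, then (15), (18), and (23) give
$$|(v_w)_j|\lesssim\Big(\frac{L^{5/2}\sqrt r}{n}+\sqrt{\frac Lr}\Big)\sqrt{(P_0)_{jj}}\lesssim\frac{L^{5/2}}{\sqrt r}\sqrt{(P_0)_{jj}}.$$
If $r=L^5$, the final bound holds because $v_w$ is a unit vector in $V_0$. In both cases, (15) yields
$$\|v_w\|_*\lesssim L^3/\sqrt r. \tag{24}$$

Replacing $G$ by $EG$ replaces $p$ by $Ep$. So (T1) gives $|h^\top p|\lesssim L|p|\le L(|w|+|P_0h|)$. Since $h^\top w=|P_0h|^2+h^\top p$, (18) and (23) give
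$$|v_w^\top h|\lesssim L^{7/2}\sqrt r. \tag{25}$$

Substituting (18), (21), (22), (24), and (25) into (12) proves the proposition. ∎

### I. Proof of Proposition 3

If $n<3L^5$, the claim follows from Lemma 2(c). Assume therefore that $n\ge3L^5$.

By rotation invariance, the law of the slack trajectory is the same for every unit objective. We may thus use the objective $c/|c|$ with $c$ standard Gaussian. W.o.p. $1\le|c|\le m$. The times $t\in[0,m]$ then correspond to equations $A^\top z=\tau c$ with $\log\tau\in[-2L,m]$, and $\log\tau$ differs from $t$ by a constant.

Fix such a $\tau$. Apply Lemma 4 to the set of pairs for which $u$ is regular and the conclusion of Proposition 2 fails. The square root and the factor $n$ in Lemma 4 are absorbed by using Proposition 2 with exponent $2K+2$. Together with Lemma 3, (5), and Lemma 1(d), this shows that w.o.p.
$$S\lesssim L\|Ph\|_*\lesssim L^{15/2}\sqrt{m_*/n},$$
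with constants independent of $\tau$.

By Fubini's theorem and Markov's inequality, w.o.p. this bound fails only on a set of values $\log\tau\in[-2L,m]$ of measure at most $m^{-2}$. On that set $S\le m$ by Lemma 2(c). Integrating $S$ gives the claim. ∎

### J. Proof of Lemma 5

We work on the event of Lemma 2. Almost surely the data are in general position. So $x^\star$ is a unique nondegenerate vertex, and $c=A_{B^\star}^\top\lambda$ with $\lambda>0$. Put $s^\star=\mathbf 1-Ax^\star$ and $\epsilon=m^{-K-5}$.

*Slacks.* If $j\notin B^\star$, then $x^\star$ is also the unique solution of the program without row $j$. The solution of that reduced program is independent of $a_j$. Every centered Gaussian density is at most $1$ on $[1/2,1]$. Hence $\min_{j\notin B^\star}s_j^\star\ge\epsilon$, except with probability $m\epsilon$.

*Multipliers.* As in Appendix I, take the objective to be $g/|g|$ with $g$ standard Gaussian. Fix $A$ with $\max_j|a_j|\le m$. Consider the normal cone of a vertex and one of its generators $a_j$. Let $\mathcal S$ be the part of the cone where $|g|\le m$ and the coefficient of $a_j$ is less than $m\epsilon$.

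The translates $\mathcal S+im\epsilon a_j$, for integers $0\le i\le1/(m^3\epsilon)$, are disjoint and lie in the cone. Each translation increases $|g|^2$ by at most $3$. Thus the Gaussian measure of $\mathcal S$ is at most $e^{3/2}m^3\epsilon$ times that of the cone. Summing over generators and vertices shows that $\min_j\lambda_j\ge\epsilon$, except with probability $O(m^4\epsilon)$.

*Separation.* At $\hat x(t)$, write $z=y+z'$. For the logarithmic barrier take $y=1/s$ and $z'=-\mathbf 1$. For the localized barrier take $y=u_+^q/s$ and $z'=\rho u$. In both cases $0\le y_js_j\le1$ and $|z'|\lesssim\sqrt m$.

We have $\tau c^\top(x^\star-\hat x)=z^\top(s-s^\star)$ and $|s-s^\star|\lesssim\sqrt m$. It follows that
$$\tau\sum_{j\in B^\star}\lambda_js_j+\sum_{j\notin B^\star}y_js_j^\star\lesssim m.$$
For $t\ge(2K+14)L$ we have $\tau\ge m^3/\epsilon^2$, so $s_j\lesssim\epsilon/m^2$ on $B^\star$. Outside $B^\star$ we have $y_j\lesssim m/\epsilon$, and either $s_j\ge1/m$ or $y_j\ge1/(4s_j)$. Hence $s_j\gtrsim\epsilon/m$ there, which gives the required separation. The failure probabilities sum to at most $m^{-K}$ for large $m$. ∎
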